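\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{DF}{Definition}[section]
\newtheorem{LM}[DF]{Lemma}
\newtheorem{PROP}[DF]{Proposition}
\newtheorem{THM}[DF]{Theorem}
\newtheorem{COR}[DF]{Corollary}
\newtheorem{PROB}[DF]{Problem}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[Rigidity of finite groups of Lie type]
{Rigidity of Finite Groups of Lie Type\\ of Small Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple group $PSL_2(q)$, $Sz(q)$ or ${}^2G_2(q)$. We prove that
every complex fusion category with the fusion rules of $G$ is equivalent to
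$\Rep G$. The same holds for $PSL_3(q)$ and $PSU_3(q)$, except possibly in some
cases where $q\pm1$ is a power of $2$. Hence these groups have no deformation
into finite quantum groups with the same fusion rules, other than Drinfeld
twists. The main tool is an integrality theorem, valid for the fusion rules of
any finite group, which we obtain by surgery on torus knots.
\end{abstract}

\maketitle

\section{Introduction}

A compact semisimple Lie group has $q$-deformations. They have the same fusion
rules as the group, but a different tensor category of representations. In
\cite[Problem 3.1]{Wang}, Wang asked whether finite groups of Lie type have
analogous deformations into finite quantum groups. The deformations constructed
in \cite{Wang} preserve the fusion rules, but they are twists and, as pointed
out there, are not the desired analog. If one takes equality of fusion rules as
the definition of a deformation (cf.\ \cite{Ban}), the question is whether a
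finite quantum group with the fusion rules of a finite group of Lie type can be
anything other than a twist of that group.

In this paper we show that it cannot for the following simple groups:
\begin{equation}\label{list}
\begin{array}{l}
PSL_2(q)\ (q\ge4),\qquad Sz(q)\ (q\ge8),\qquad {}^2G_2(q)\ (q\ge27),\\[2pt]
PSL_3(q),\text{ where $q=3$ or $q+1$ is not a power of $2$},\\[2pt]
PSU_3(q),\text{ where $q=3$, or $q>3$ and $q-1$ is not a power of $2$}.
\end{array}
\end{equation}
In fact we prove that {\em every fusion category with the fusion rules of one of
these groups $G$ is equivalent to $\Rep G$}. No braiding, unitary structure or
fiber functor is assumed. The list contains all minimal simple groups. It also
contains all simple groups of Lie rank one, except $PSU_3(q)$ for $q=9$ and for
Fermat primes $q>3$. For the covering groups $SL_2(q)$, $SL_3(q)$ and $SU_3(q)$,
the only freedom is a $3$-cocycle on the dual of the center. This is a finite
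counterpart of the theorem of Kazhdan and Wenzl on $SL_n(\CC)$ \cite{KW}: their
cocycle is still present, but their deformation parameter is not. The groups
omitted from \eqref{list}, in particular those of higher rank, remain open.

The closest earlier results are the following. Etingof, Nikshych and Ostrik
proved the statement for $G=A_5$. They also showed that a simple weakly
group-theoretical fusion category is pointed or is the representation category
of a simple group \cite[Sect.\ 9]{ENO3}. Whether every integral fusion category
is weakly group-theoretical is their Question 2, which is open. Liu, Palcoux and
Ren \cite{LPR} studied the fusion rules of $PSL_2(q)$ in connection with this
question, and proved that a non-pointed simple fusion category is braided unless
its Drinfeld center is simple. The difficulty is therefore to exclude a simple
center. As far as we know, this had not been done for any infinite family of
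non-abelian simple groups.

Our method is to carry part of Brauer's local character theory over to the
center. By Ng and Schauenburg \cite{NS}, the modular representation of the center
is a product of commuting representations, one for each prime $r$. We show that
the factor at $r$ preserves $r$-blocks and has only powers of $r$ in its
denominators. These statements correspond to Brauer's block orthogonality and to
Frobenius' theorem on the equation $x^n=1$. A count of norms, modeled on the
exceptional characters of Brauer and Suzuki, then produces two simple objects of
consecutive dimensions. For $\Rep PSL_2(q)$ they are the representations of
degrees $q$ and $q\pm1$. We conclude by the categorical form of Burnside's
argument from \cite{ENO3}.

The paper is organized as follows. In Sect.\ 2 we recall the modular
representation and prove the statement on blocks. In Sect.\ 3 we prove the
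integrality theorem (Theorem \ref{integrality}). These two sections apply to
every finite group. In Sect.\ 4 we construct the two simple objects
(Theorem \ref{consecutive}). In Sect.\ 5 we deduce the main result,
Theorem \ref{main}, and treat the covering groups.

\medskip\noindent
{\em Conventions.} Fusion categories are over $\CC$; our general reference is
\cite{EGNO}. A fusion category $\cC$ {\em has the fusion rules of} $G$ if its
Grothendieck ring $K(\cC)$ is identified with the character ring $R(G)$, simple
objects corresponding to irreducible characters. The fusion rules of a finite
quantum group are those of its category of representations. We write $\mu_n$ for
the group of $n$-th roots of unity and $\ZZ_{(r)}$ for the localization of $\ZZ$
at a prime $r$. An algebraic number is {\em $r$-integral} if it is integral over
$\ZZ_{(r)}$.

\section{Local factors of the modular representation}

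In this section and the next, $G$ is any finite group, $D=|G|$, and $\cC$ is a
fusion category with the fusion rules of $G$. We give $\cC$ its spherical
structure with positive dimensions \cite[Propositions 8.23, 8.24]{ENO1}.

Let $\cZ$ be the Drinfeld center of $\cC$, let $F:\cZ\to\cC$ be the forgetful
functor, and let $I$ be the set of simple objects of $\cZ$. For $W\in I$, let
$d_W$ be its dimension, $\theta_W$ its twist, and $\chi_W\in R(G)$ the class of
$F(W)$. Thus $\chi_W$ is a character of $G$ of degree $d_W$. The space $\CC^I$
has the orthonormal basis $(e_W)$. Let $N_X$ be the matrix of multiplication by
$X$ in $K(\cZ)$. We use the following known facts.

\medskip
(F1). The category $\cZ$ is modular of dimension $D^2$, its Gauss sums equal $D$,
and each $d_W$ divides $D$. The normalized $S$-matrix is symmetric and unitary,
with $S_{W\one}=d_W/D$. The characters of $K(\cZ)$ are the maps
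$\omega_W(X)=S_{WX}/S_{W\one}$. Their values are cyclotomic integers, and
$SN_XS^{-1}=\operatorname{diag}(\omega_W(X))$. See \cite[Ch.\ 8]{EGNO} and
\cite[Sect.\ 1]{NS}.

(F2). For each conjugacy class $c$ of $G$ there is an object $X_c\in I$ with
\begin{equation}\label{Xc}
d_{X_c}=|c|,\qquad \theta_{X_c}=1,\qquad S_{WX_c}=|c|\,\chi_W(c)/D .
\end{equation}
These objects are distinct, $X_{\{1\}}=\one$, and they are exactly the $W$ for
which $\chi_W$ contains the trivial character
\cite[Sect.\ 2.2 and Theorem 2.13]{Os}.

(F3). Let $\Theta=\operatorname{diag}(\theta_W)$, and let $N$ be its order. There
is a representation $\rho$ of $SL_2(\ZZ/N\ZZ)$ on $\CC^I$ with
$$\rho\begin{pmatrix}0&-1\\1&0\end{pmatrix}=S,\qquad
\rho\begin{pmatrix}1&1\\0&1\end{pmatrix}=\Theta$$
\cite[Sect.\ 6]{NS}. Each Galois automorphism $\sigma$ induces a permutation
$\hat\sigma$ of $I$ with $\theta_{\hat\sigma W}=\sigma^2(\theta_W)$ and
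$\sigma(S_{XW})=\pm S_{X,\hat\sigma W}$, where the sign does not depend on $X$
\cite[Theorem II]{DLN}.

(F4). Let $\cD$ be any spherical fusion category, $V$ an object of $\cD$, and $W$
a simple object of its center. For $n\ge1$, the half-braiding of $W$ defines a
rotation operator $E$ on $\Hom(F(W),V^{\otimes n})$ with $E^n=\theta_W^{-1}$. Up
to replacing $W$ by its dual, the trace of $E$ is
$$\sum_Y S_{WY}\,\theta_Y^n\,\dim\Hom(F(Y),V),$$
where $F$, $S$, $\theta$ and the simple objects $Y$ refer to the center of $\cD$
\cite[Sects.\ 2, 5]{NS}.

\medskip
We apply (F4) to $\cD=\cC$ and to $\cD=\cZ$. In the second case the center is
$\cZ\boxtimes\cZ^{\rm rev}$, and $X\boxtimes Y$ has twist $\theta_X/\theta_Y$ and
underlying object $X\otimes Y$. Since $E$ has finite order, this case shows that
\begin{equation}\label{rot}
S\Theta^nN_X\Theta^{-n}S^{-1}\ \text{ has algebraic integer entries for all }n\ge1
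\end{equation}
(cf.\ \cite[Sect.\ 8]{NS}).

For a class function $f$ on $G$, put $\xi_f=\sum_cf(c)e_{X_c}$. By \eqref{Xc},
\begin{equation}\label{Sxi}
\Theta\xi_f=\xi_f,\qquad (S\xi_f)_W=\frac1D\sum_{g\in G}\chi_W(g)f(g).
\end{equation}

Let $r$ be a prime, and write $N=N_rN_{r'}$ with $N_r$ a power of $r$ and
$r\nmid N_{r'}$. Then
$$SL_2(\ZZ/N\ZZ)=SL_2(\ZZ/N_r\ZZ)\times SL_2(\ZZ/N_{r'}\ZZ).$$
Let $\Gamma_r$ and $\Gamma_{r'}$ be the images of the two factors under $\rho$.
They are commuting finite groups of unitary matrices, and $\Gamma_{r'}$ is the
product of the $\Gamma_{r_1}$ for the primes $r_1\ne r$. Write accordingly
$S=S_rS_{r'}$ and $\Theta=\Theta_r\Theta_{r'}$. The diagonal entries
$\theta_{W,r}$ of $\Theta_r$ are the $r$-parts of the roots of unity $\theta_W$.
A multiplication of $2\times2$ matrices gives
\begin{equation}\label{braid}
S_r^{-1}\Theta_rS_r=S\Theta_rS^{-1}=\Theta_r^{-1}S_r^{-1}\Theta_r^{-1}.
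\end{equation}
Hence $S_r$ is symmetric, and $\Gamma_r$ is generated by $\Theta_r$ and
$S\Theta_rS^{-1}=S^{-1}\Theta_rS$.

\begin{PROP}\label{field}
The matrices in $\Gamma_r$ have entries in $\QQ(\mu_{r^\infty})$.
\end{PROP}

\begin{proof}
The $(X,Y)$ entry of $S\Theta_rS^{-1}$ is
$\sum_WS_{XW}\theta_{W,r}\overline{S_{YW}}$. By (F3), a Galois automorphism that
fixes $\mu_{r^\infty}$ permutes the terms of this sum.
\end{proof}

Fix a sufficiently large number field, a prime $\mathfrak r$ of it above $r$, and
let $O$ be the ring of integers of the completion at $\mathfrak r$.

\begin{LM}\label{idem}
Let $\cD$ be $\cC$ or $\cZ$, and let $(\ ,\ )$ be the bilinear form on
$K(\cD)\otimes O$ for which the simple objects are orthonormal. Let $W$ be a
simple object of the center of $\cD$ whose twist has order divisible by $r$. Then
$(F(W),b)=0$ for every idempotent $b\in K(\cD)\otimes O$.
\end{LM}

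\begin{proof}
The category $\cD$, its spherical structure and the half-braiding of $W$ are
defined over some number field $k_0$ (see \cite[Sect.\ 2]{ENO1}). So the operator
$E$ of (F4) has a matrix over $k_0$, for every $V$ and $n$. Take $n=r^j$. Every
eigenvalue $\zeta$ of $E$ is a root of unity of order divisible by $r^{j+1}$, so
$r^j$ divides $[k_0(\zeta):k_0][k_0:\QQ]$. Factoring the characteristic
polynomial of $E$ over $k_0$, we get
\begin{equation}\label{div}
r^j\ \text{ divides }\ [k_0:\QQ]\cdot(F(W),V^{r^j}).
\end{equation}

The commutative ring $K(\cD)\otimes O$ is a product of complete local rings with
residue field $O/\mathfrak r$, one for each primitive idempotent $b$. Let
$\tau_b(V)\in O$ be the Teichm\"uller lift of the residue of $V$ in the factor
of $b$. Then $V^{r^{j!}}$ converges to $\sum_b\tau_b(V)b$ as $j\to\infty$. By
\eqref{div},
$$\sum_b\tau_b(V)\,(F(W),b)=0\quad\text{for every object }V.$$
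The $\tau_b$ are distinct characters of the multiplicative monoid of classes of
objects, so they are linearly independent. The lemma follows.
\end{proof}

Two objects $W,W'\in I$ lie in the same {\em $r$-block} if
$\omega_W\equiv\omega_{W'}\pmod{\mathfrak r}$. The block of $\one$ is the
{\em principal} block. For $g\in G$, let $g_{r'}$ be the $r'$-part of $g$.

\begin{PROP}\label{blocks}
(1). If $f(g)=f(g_{r'})$ for all $g\in G$, then $\Gamma_r$ fixes $\xi_f$.

(2). For each $r$-block $B$, the subspace $\CC^B$ is invariant under $\Gamma_r$.
\end{PROP}

\begin{proof}
(1). Such functions are linear combinations of idempotents of $R(G)\otimes O$
\cite[Sect.\ 11.4]{Se}. By Lemma \ref{idem} and \eqref{Sxi}, $(S\xi_f)_W=0$
whenever $\theta_{W,r}\ne1$. Thus $\xi_f$ is fixed by $\Theta_r$ and by
$S^{-1}\Theta_rS$.

(2). Let $b\in K(\cZ)\otimes O$ be the idempotent of $B$. Lemma \ref{idem} for
$\cD=\cZ$ gives $(X\otimes Y^*,b)=0$ unless $\theta_{X,r}=\theta_{Y,r}$. So $N_b$
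commutes with $\Theta_r$. The projection onto $\CC^B$ is $SN_bS^{-1}$, so it
commutes with $S\Theta_rS^{-1}$. Being diagonal, it also commutes with
$\Theta_r$.
\end{proof}

\section{Integrality via surgery on torus knots}

In this section we bound the denominators of $\Gamma_r$. We use the
Reshetikhin--Turaev invariant $\tau$ of $\cZ$, normalized by $\tau(S^3)=1/D$
\cite[Chs.\ II, IV]{Tu}. Since the Gauss sums equal $D$, there is no framing
anomaly. For closed $3$-manifolds containing colored framed links, $\tau$ has the
following properties.

\medskip
(a). It is unchanged if the framing of a surgery curve is changed by a multiple
of $N$. This is immediate from the surgery formula, since $\Theta^N=1$.

(b). $\tau(M_1\#M_2)=D\,\tau(M_1)\tau(M_2)$.

(c). The state space of the torus is $\CC^I$, where $e_X$ is the solid torus with
core colored by $X$, and the mapping class group acts by $\rho$.

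(d). The invariant of the mapping torus of a surface with marked points is the
trace of the monodromy on the state space.

\begin{LM}\label{knot}
For all $X,Y\in I$, the number $D\,(S_{r'})_{X\one}\,(S_r)_{Y\one}$ is an
integer.
\end{LM}

\begin{proof}
The vector $Se_\one$ is rational and $S_re_\one=S_{r'}^{-1}Se_\one$. So
$S_re_\one$ is rational by Proposition \ref{field}. As $S_r$ is symmetric and
unitary, it follows that $S_r^{-1}e_\one=S_re_\one$. The same holds for $S_{r'}$.
Thus orientation conventions play no role below, and it suffices to prove that
our number is an algebraic integer.

Choose a power $m>1$ of $r$ and an integer $n>1$ prime to $r$ with
$$(m,n)\equiv(0,1)\pmod{N_r},\qquad (m,n)\equiv(1,0)\pmod{N_{r'}}.$$
Write $S^3$ as a union of solid tori $H_1$ and $H_2$, and color their cores by
$X$ and $Y$. Let $K$ be the torus knot on their common boundary that winds $m$
times along $H_1$ and $n$ times along $H_2$. Let $M_j$ be the result of
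$j$-surgery on $K$, with the two colored cores in it. Since $N$ divides $mn$,
(a) gives
$$\tau(M_0)=\tau(M_{mn}).$$

The framing $mn$ is the one induced by the torus $\partial H_1$. Hence $M_{mn}$
is a connected sum $L_1\#L_2$ of lens spaces \cite{Mos}, where $L_i$ is obtained
from $H_i$ by attaching a solid torus with meridian $K$. In the basis (meridian,
longitude), $K$ is $(n,m)$ on $\partial H_1$ and $(m,n)$ on $\partial H_2$. By (c),
the solid torus attached to $H_1$ defines the vector $\rho(\gamma)e_\one$, where
$\gamma\in SL_2(\ZZ)$ has first column $(n,m)$. As $\Theta e_\one=e_\one$, this
vector depends only on $(n,m)$ modulo $N$, and so it is $S_{r'}e_\one$. For $H_2$
we get $S_re_\one$. With the cores suitably oriented and framed, (b) now gives
$$\tau(M_{mn})=D\,(S_{r'})_{X\one}\,(S_r)_{Y\one}.$$

On the other hand, $K$ is fibered with monodromy of order $mn$. Explicitly, $K$
is the link of the singularity $z^m+w^n=0$, the fibration is the argument of
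$z^m+w^n$, and the monodromy is the return map of the flow
$(z,w)\mapsto(e^{in\varphi}z,e^{im\varphi}w)$. The two cores are orbits of this
flow. Therefore $M_0$ is the mapping torus of a periodic map of a closed surface
with marked points. The $mn$-th power of the induced operator is a product of
twists at the marked points, so the operator has finite order. By (d),
$\tau(M_0)$ is a sum of roots of unity.
\end{proof}

\begin{THM}\label{integrality}
Let $\cC$ have the fusion rules of a finite group. Then for every prime $r$ the
matrices in $\Gamma_{r'}$ have $r$-integral entries. Consequently the matrices in
$\Gamma_r$ have entries in $\ZZ[1/r,\mu_{r^\infty}]$.
\end{THM}

\begin{proof}
Let $G_0$ be the set of elements of $G$ of order prime to $r$, and let $f$ be its
characteristic function. The number $|G_0|$ is prime to $r$. Indeed, a Sylow
$r$-subgroup $R$ acts on $G_0$ by conjugation, and its fixed points form the
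normal $r$-complement of $C_G(R)$.

By Proposition \ref{blocks}(1), applied to all primes other than $r$, the vector
$\xi_f$ is fixed by $\Gamma_{r'}$. Hence
$$\sum_{c\subset G_0}(S_r)_{X_c\one}=\langle S_re_\one,\xi_f\rangle
=\langle Se_\one,\xi_f\rangle=|G_0|/D .$$
Summing the integers of Lemma \ref{knot} over $Y=X_c$, $c\subset G_0$, we find
that $|G_0|(S_{r'})_{X\one}$ is an integer. So the vector $S_{r'}e_\one$ is
$r$-integral.

Choose $n\ge1$ with $\Theta^n=\Theta_r$. Since $SN_XS^{-1}$ is diagonal,
\eqref{braid} gives
$$S_{r'}N_XS_{r'}^{-1}=S_r^{-1}(SN_XS^{-1})S_r
=\Theta_r\,(S\Theta^nN_X\Theta^{-n}S^{-1})\,\Theta_r^{-1}.$$
This matrix has algebraic integer entries by \eqref{rot}. Therefore every column
$S_{r'}e_X=(S_{r'}N_XS_{r'}^{-1})S_{r'}e_\one$ of $S_{r'}$ is $r$-integral. The
finite group $\Gamma_{r'}$ is generated by $S_{r'}$ and $\Theta_{r'}$, which
proves the first assertion. The second follows from Proposition \ref{field} and
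the first assertion for all primes other than $r$.
\end{proof}

\noindent
{\em Remark.} For $\cC=\Rep G$, the entry $(S_{r'})_{\one\one}$ is the proportion
of $r$-elements in $G$. Its $r$-integrality is the theorem of Frobenius that the
number of $r$-elements is divisible by the order of a Sylow $r$-subgroup.

\section{Two simple objects of consecutive dimensions}

In this section $G$ is a non-abelian simple group, and $\cC$ has the fusion rules
of $G$. We work at a single prime of the following kind.

\begin{DF}\label{adm}
An odd prime $\ell$ dividing $|G|$ is {\bf admissible} if a Sylow $\ell$-subgroup
$P$ of $G$ is cyclic and the following hold.

(1). There is an abelian subgroup $T$ with $C_G(a)=T$ for all $1\ne a\in P$, and
$|N_G(P):T|=2$.

(2). Put $s=|T|/\ell$. Every non-trivial irreducible character $\chi$ of $G$
satisfies $\chi(1)>2s\max(1,|\chi(a)|)$ for all $1\ne a\in P$.
\end{DF}

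Fix an admissible prime $\ell$, a prime $\mathfrak l$ above it, and put
$$t=|P|=\ell^k,\qquad h=|G:T|.$$
Then $h$ is even and prime to $\ell$, and $h>3$. By Burnside's fusion lemma, two
elements of $P$ are conjugate in $G$ exactly when they are equal or inverse. So
the set $A$ of classes of non-trivial $\ell$-elements has $(t-1)/2$ members, each
of size $h$. Since $\chi_W(a)\equiv d_W\pmod{\mathfrak l}$, the objects $X_a$,
$a\in A$, lie in the principal $\ell$-block.

\begin{LM}\label{gcd}
Let $Z\ne\one$ lie in the principal $\ell$-block. Then $d_Z$ divides $hs$, and
$\gcd(d_Z,h)>2s$.
\end{LM}

\begin{proof}
The element $(d_Z/D)^2\sum_X\overline{\omega_Z(X)}X$ takes the value $1$ under
$\omega_Z$ and $0$ under $\omega_\one$. Its coefficients therefore cannot all be
$\ell$-integral. So $\ell$ divides $D/d_Z$, that is, $d_Z$ divides $D/\ell=hs$.

Suppose that $Z=X_c$. Then $\ell$ divides $D/|c|$, so $c$ meets $T$. As $T$ is
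abelian, $|c|$ divides $h$. The permutation character of $G$ on $c$ has a
non-trivial constituent, so $\gcd(d_Z,h)=|c|>2s$.

Otherwise $\chi_Z$ has no trivial constituent, and $|\chi_Z(a)|<d_Z/2s$ for all
$a\in A$. The algebraic integer $\omega_Z(X_a)=h\chi_Z(a)/d_Z$ is congruent to
$h$ modulo $\mathfrak l$, so it is not zero. Hence $\gcd(d_Z,h)\chi_Z(a)/d_Z$ is
a non-zero algebraic integer. Its conjugates are obtained by changing $a$, and
one of them has absolute value at least $1$. This gives the inequality.
\end{proof}

We also need an elementary fact on roots of unity.

\begin{LM}\label{coset}
Let $k\ge1$, and let $c:\mu_{\ell^\infty}\to\ZZ_{(\ell)}$ have finite support.
Suppose that the numbers
$$v_i=\ell^{-k}\sum_\zeta c(\zeta)\zeta^{\ell^i},\qquad 0\le i\le k,$$
are $\ell$-integral, and that $v_{k-1}\not\equiv v_k\pmod{\mathfrak l}$. Then
there is a coset of $\mu_{\ell^k}$ on which all values of $c$ are non-zero
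modulo $\ell$.
\end{LM}

\begin{proof}
Write $v_0=\sum c_0(\zeta)\zeta$ with $c_0(\zeta)\in\ZZ_{(\ell)}$. The rational
linear relations in $\mu_{\ell^\infty}$ are spanned by the sums over cosets of
$\mu_\ell$. So $c-\ell^kc_0$ is constant on these cosets.

If $k=1$, it remains to see that $c\not\equiv0\pmod\ell$. Otherwise $v_0$ and
$v_1$ would both be congruent to $\sum c(\zeta)/\ell$.

If $k>1$, put $c'(\eta)=\ell^{-1}\sum_{\zeta^\ell=\eta}c(\zeta)$. Then $c'$ has
values in $\ZZ_{(\ell)}$, and $c'(\zeta^\ell)\equiv c(\zeta)\pmod\ell$. It
satisfies the hypotheses for $k-1$, with the numbers $v_1,\dots,v_k$. We conclude
by induction.
\end{proof}

Choose a faithful linear character $\lambda$ of $P$, and put
$$f=|T:P|^{-1}\operatorname{Ind}_P^G(\lambda-1)\in R(G)\otimes\ZZ_{(\ell)},
\qquad u=S_\ell\,\xi_f .$$
The function $f$ vanishes outside the classes in $A$, and equals
$\lambda+\lambda^{-1}-2$ on $P$. Hence
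\begin{equation}\label{sums}
\sum_{a\in A}f(a)=-t,\qquad \|u\|^2=\sum_{a\in A}f(a)^2=3t .
\end{equation}

\begin{PROP}\label{vector}
(1). The entries of $u$ are integers, and they vanish outside the principal
$\ell$-block.

(2). There is a coset of $\mu_t$ each of whose elements equals $\theta_{W,\ell}$
for some $W$ with $u_W\ne0$.
\end{PROP}

\begin{proof}
(1). By Theorem \ref{integrality}, the entries of $u$ lie in
$\ZZ[1/\ell,\mu_{\ell^\infty}]$. We also have $u=S_{\ell'}^{-1}S\xi_f$, and
$S\xi_f$ has entries in $\ZZ_{(\ell)}$ by \eqref{Sxi}. By the same theorem, the
entries of $u$ are $\ell$-integral and lie in a field generated by roots of unity
of order prime to $\ell$. So they lie in $\ZZ$. The statement on the support
follows from Proposition \ref{blocks}(2).

(2). For $j=\ell^i$, $i\ge0$, put
$$\nu_i=\frac1D\sum_W(S\xi_f)_W\,d_W\,\theta_W^j .$$
Write $f=\sum_Vn_VV$ with $V$ simple in $\cC$. By (F4) for the unit object of the
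center, $\nu_i=\sum_Vn_V\operatorname{Tr}E_V$, where $E_V$ acts on
$\Hom(\one,V^{\otimes j})$ and $E_V^j=1$. Thus
$\nu_i\in\ZZ_{(\ell)}[\mu_{\ell^\infty}]$, and modulo $\mathfrak l$,
$$\nu_i\equiv\sum_Vn_V\langle V^j,1\rangle_G\equiv\langle f^j,1\rangle_G
=\frac{\langle(\lambda+\lambda^{-1}-2)^j,1\rangle_P}{2|T:P|}
\equiv\frac{\langle\lambda^j+\lambda^{-j}-2,1\rangle_P}{2|T:P|}.$$
In particular $\nu_{k-1}\not\equiv0$ and $\nu_k\equiv0$.

For $\zeta\in\mu_{\ell^\infty}$, put
$$c(\zeta)=\sum_{W:\ \theta_{W,\ell}=\zeta}(S\xi_f)_W\,d_W\,\theta_{W,\ell'},$$
where $\theta_{W,\ell'}=\theta_W/\theta_{W,\ell}$. Consider the Galois
automorphism that fixes $\mu_{\ell^\infty}$ and raises roots of unity of order
prime to $\ell$ to the power $\ell^i$. It fixes $\nu_i$ and sends
$\sum c(\zeta)\zeta^{\ell^i}$ to $D\nu_i$. Therefore
$$\sum_\zeta c(\zeta)\zeta^{\ell^i}=D\nu_i\qquad(i\ge0).$$
Conjugating these identities by automorphisms that fix $\mu_{N_{\ell'}}$, we see
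that the whole Fourier transform of $c$ lies in $\QQ(\mu_{\ell^\infty})$. Hence
so does $c$. Its values also lie in $\ZZ_{(\ell)}[\mu_{N_{\ell'}}]$, so they lie
in $\ZZ_{(\ell)}$.

Since $D/t$ is prime to $\ell$, Lemma \ref{coset} applies. For every $\zeta$ in
some coset of $\mu_t$ we get $c(\zeta)\ne0$, so $S\xi_f$ has a non-zero component
in the $\zeta$-eigenspace of $\Theta_\ell$. The same is true of
$u=S_{\ell'}^{-1}S\xi_f$, because $S_{\ell'}$ commutes with $\Theta_\ell$.
\end{proof}

These facts leave very little room in the equation $\|u\|^2=3t$.

\begin{THM}\label{consecutive}
If $\ell$ is admissible, then the principal $\ell$-block contains objects
$Z_1,Z_2$ of dimension greater than $1$ with $|d_{Z_1}-d_{Z_2}|=1$.
\end{THM}

\begin{proof}
Divide $I$ into three parts:
$$I_0=\{\one\}\cup\{X_a:a\in A\},\qquad I_1=\{W:\theta_{W,\ell}\ne1\},\qquad
I_2=I\setminus(I_0\cup I_1).$$
By Proposition \ref{blocks}(1), the vector $\xi=\sum_{W\in I_0}e_W$ is fixed by
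$\Gamma_\ell$. This has two consequences. First,
\begin{equation}\label{I0}
\sum_{W\in I_0}u_W=\langle u,\xi\rangle=\langle\xi_f,\xi\rangle=-t .
\end{equation}
Second, $S\xi$ is fixed by $\Theta_\ell$, so $d_W+h\sum_{a\in A}\chi_W(a)=0$ for
$W\in I_1$. Hence $h$ divides $d_W$ for all $W\in I_1$.

If $v$ is fixed by $\Theta_\ell$, then \eqref{braid} gives
$\langle\Theta_\ell u,S_\ell v\rangle=\langle\xi_f,S_\ell v\rangle$. Taking
$v=S_{\ell'}e_\one$ and $v=\xi_f$, we obtain
\begin{equation}\label{two}
\sum_W\theta_{W,\ell}\,u_Wd_W=-th,\qquad
\sum_W\theta_{W,\ell}\,u_W^2=\sum_{a\in A}f(a)u_{X_a}.
\end{equation}
Reducing the first identity modulo $h$ gives
\begin{equation}\label{cong}
u_\one+\sum_{W\in I_2}u_Wd_W\equiv0\pmod h .
\end{equation}

Put $\delta=\sum_{W\in I_0}(u_W+1)(u_W+2)$. This is a sum of non-negative even
integers. Since $|I_0|=(t+1)/2$, \eqref{I0} gives
$\sum_{I_0}u_W^2=2t-1+\delta$. By Proposition \ref{vector}(2),
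$\sum_{I_1}u_W^2\ge t-1$. So \eqref{sums} implies
\begin{equation}\label{room}
\delta+\sum_{W\in I_2}u_W^2\le2 .
\end{equation}
Thus $u$ has at most two non-zero entries in $I_2$, and these are $\pm1$.

Suppose it has none. By \eqref{room}, $-3\le u_\one\le0$, so $u_\one=0$ by
\eqref{cong}. Then the term of $\one$ in $\delta$ is $2$, so
$u_{X_a}\in\{-1,-2\}$ for all $a$. This gives $\sum_{I_0}u_W\ge-(t-1)$, contrary
to \eqref{I0}.

Hence $\delta=0$. By \eqref{I0}, exactly one entry of $u$ in $I_0$ is $-1$, and
the others are $-2$. If there were just one $Z\in I_2$ with $u_Z\ne0$, then
\eqref{cong} would give $\gcd(d_Z,h)\le2$, contrary to Lemma \ref{gcd}. So there
are two such objects, $Z_1$ and $Z_2$. They lie in the principal block. Let
$d_1,d_2$ be their dimensions.

It follows that $\sum_{I_1}u_W^2=t-1$. So the coset in
Proposition \ref{vector}(2) is $\mu_t$, and each $\zeta\ne1$ in $\mu_t$ accounts
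for exactly $1$ in this sum. The left side of the second identity in \eqref{two}
is therefore $(2t-1)+2-1=2t$. If $u_{X_a}=-1$ for some $a$, the right side would
be $2t+f(a)$. But $f(a)\ne0$, since $\lambda$ is faithful. So $u_\one=-1$, and
\eqref{cong} becomes
\begin{equation}\label{final}
\pm d_1\pm d_2\equiv1\pmod h .
\end{equation}

By \eqref{final}, $d_1$ is prime to $g=\gcd(d_2,h)$. By Lemma \ref{gcd}, both
numbers divide $hs$, and $g>2s$. Hence $d_1\le hs/g<h/2$. In the same way
$d_2<h/2$. As $h$ is even, $d_1+d_2\le h-2$. So the congruence \eqref{final} is
an equality. Finally $d_1,d_2>1$ by Lemma \ref{gcd}.
\end{proof}

\begin{COR}\label{notsimple}
If $G$ has an admissible prime, then $\cZ$ has a non-trivial proper fusion
subcategory.
\end{COR}

\begin{proof}
We argue as in \cite[Sect.\ 7]{ENO3}. We may assume $\ell\nmid d_1$. Then
$\omega_{Z_2}(Z_1)\equiv d_1\not\equiv0\pmod{\mathfrak l}$. Since $d_1$ and $d_2$
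are coprime,
$$\alpha=\omega_{Z_2}(Z_1)/d_1=\omega_{Z_1}(Z_2)/d_2$$
is a non-zero algebraic integer. It is the normalized trace of the squared
braiding of $Z_1^*$ and $Z_2$. So it is an average, with positive rational
weights, of the eigenvalues of this operator, which are roots of unity. Taking
the norm of $\alpha$ shows that these eigenvalues are all equal. Thus the squared
braiding is a scalar, and $Z_2$ centralizes $Z_1\otimes Z_1^*$. The subcategory
generated by $Z_1\otimes Z_1^*$ is non-trivial. It is proper because $\cZ$ is
modular.
\end{proof}

\section{Deformations of finite groups of Lie type}

We now apply this to the groups in \eqref{list}.

\begin{PROP}\label{groups}
If $G$ is in the list \eqref{list} and $\cC$ has the fusion rules of $G$, then
$\cZ$ has a non-trivial proper fusion subcategory.
\end{PROP}

\begin{proof}
In all cases but the last we exhibit an admissible prime. Condition (1) of
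Definition \ref{adm} is part of the known structure of these groups, so we check
condition (2). Throughout, $1\ne a\in P$ and $\chi$ is a non-trivial irreducible
character.

\smallskip
{\em $PSL_2(4)=PSL_2(5)=A_5$.} Take $\ell=3$, so that $s=1$. Here $\chi(1)\ge3$
and $|\chi(a)|\le1$.

\smallskip
{\em $PSL_2(q)$, $q\ge7$.} Let $T$ be a torus of order
$(q+\varepsilon)/\gcd(2,q-1)$. We choose $\varepsilon=\pm1$ so that $|T|$ is odd
if $q$ is odd, and prime to $3$ if $q$ is even. Let $\ell$ be a prime divisor of
$|T|$. Either $\chi(a)=0$ and $\chi(1)\ge|T|>2s$, or $|\chi(a)|\le2$ and
$\chi(1)\in\{q,q-\varepsilon\}$; the tables are in \cite[Sect.\ 3]{LPR}. We have
$4s\le2(q+\varepsilon)/3$ for odd $q$ and $4s\le4(q+\varepsilon)/5$ for even $q$.
In both cases $4s<\min(q,q-\varepsilon)$; note that $\varepsilon=-1$ for $q=8$.
This case includes $PSL_3(2)=PSL_2(7)$.

\smallskip
{\em $Sz(q)$ and ${}^2G_2(q)$.} Let $\ell$ be an odd prime divisor of $q-1$. Then
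$T$ is cyclic of order $q-1$, so $|\chi(a)|\le\sqrt{q-1}$. The least non-trivial
degrees are $(q-1)\sqrt{q/2}$ and $q^2-q+1$ respectively \cite{Su,Ward}. Both
exceed $\frac23(q-1)^{3/2}$.

\smallskip
{\em $PSL_3(q)$ and $PSU_3(q)$, $q\ge4$.} Put $\varepsilon=1$ in the first case
and $\varepsilon=-1$ in the second. By assumption $q+\varepsilon$ has an odd
prime divisor $\ell$. The torus $T$ is cyclic of order
$(q^2-1)/\gcd(3,q-\varepsilon)$, so $2s\le\frac23(q^2-1)$. By \cite{SF},
$\chi(1)\ge q^2+\varepsilon q>2s$. Moreover $|\chi(a)|\le1$ unless
$\chi(1)=q^3-\varepsilon$, and in that case $|\chi(a)|\le2$ and $\chi(1)>4s$.

\smallskip
{\em $PSL_3(3)$ and $PSU_3(3)$.} Here $D=2^4\cdot3^3\cdot13$ or
$2^5\cdot3^3\cdot7$, and an element $a$ of order $\ell=13$ or $7$ generates its
centralizer. By \eqref{Xc} and the unitarity of $S$,
$$\sum_Wd_W\chi_W(a)=0,\qquad \sum_W|\chi_W(a)|^2=\ell^2 .$$
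The first identity shows that there is $W\ne\one$ with $3\nmid d_W$ and
$\chi_W(a)\ne0$. The second shows that all conjugates of $\chi_W(a)$ have
absolute value less than $\ell$, so $\ell$ does not divide $\chi_W(a)$. Since
$\omega_W(X_a)=D\chi_W(a)/\ell d_W$ is an algebraic integer, $\ell\nmid d_W$.
Thus $d_W$ is a power of $2$, and $d_W>1$ by (F2). By
\cite[Corollary 7.2]{ENO3}, an integral modular category with a simple object of
prime power dimension greater than $1$ has a non-trivial symmetric subcategory.
Such a subcategory is proper.
\end{proof}

\begin{THM}\label{main}
Let $G$ be one of the groups \eqref{list}. Every fusion category with the fusion
rules of $G$ is tensor equivalent to $\Rep G$. In particular, if $A$ is the
function algebra of a finite quantum group with the fusion rules of $G$, then the
dual Hopf algebra of $A$ is isomorphic to a Drinfeld twist of $\CC G$.
\end{THM}

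\begin{proof}
The first step is the argument of \cite{LPR} mentioned in the introduction. Let
$\cD\subset\cZ$ be the subcategory given by Proposition \ref{groups}. Its
centralizer $\cD'$ is also non-trivial, and $\dim\cD\cdot\dim\cD'=D^2$. Since $G$
is simple, $\cC$ has no non-trivial proper fusion subcategory. By (F2), $\chi_W$
has a non-trivial constituent for every $W\ne\one$. So $F$ is surjective on $\cD$
and on $\cD'$, and both have dimension at least $D$. Hence $\dim\cD=D$, and
$F:\cD\to\cC$ is an equivalence \cite[Sect.\ 6.3]{EGNO}.

Thus $\cC$ is braided. Its symmetric center is either trivial or all of $\cC$. In
the first case $\cC$ is modular, so $\chi(1)^2$ divides $|G|$ for every
irreducible $\chi$ \cite[Sect.\ 8.14]{EGNO}. The Steinberg character shows that
this is false. So $\cC$ is symmetric, and by Deligne's theorem
\cite[Sect.\ 9.9]{EGNO} it is tensor equivalent to $\Rep G'$ for a finite group
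$G'$.

The group $G'$ has the character table of $G$, so it is simple of order $|G|$. By
\cite{KLST}, the only group in \eqref{list} that shares its order with another
simple group is $PSL_3(4)$. That other group is $A_8$, which has a different
number of classes. Hence $G'\cong G$. The last assertion follows because fiber
functors on $\Rep G$ are given by twists \cite[Sect.\ 5.14]{EGNO}.
\end{proof}

For groups with a center there is one more way to deform, already present in
\cite{KW}.

\begin{THM}\label{covers}
Let $\tilde G$ be $SL_2(q)$, $SL_3(q)$ or $SU_3(q)$, with center $Z$, and assume
that $G=\tilde G/Z$ is in the list \eqref{list}. Every fusion category with the
fusion rules of $\tilde G$ is equivalent to $\Rep\tilde G$ with its associativity
constraint multiplied by a $3$-cocycle of the grading group $\hat Z$.
\end{THM}

\begin{proof}
We may assume that $m=|Z|$ is $2$ or $3$. Such a category is graded by $\hat Z$,
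say $\cC=\bigoplus\cC_i$, and $\cC_0\simeq\Rep G$ by Theorem \ref{main}. The
center of $\Rep G$ has no non-trivial invertible objects. By
\cite[Theorem 1.3]{ENO2}, the extension is therefore determined, up to a
$3$-cocycle of $\hat Z$, by a homomorphism
$$\varphi:\hat Z\longrightarrow\operatorname{BrPic}(\Rep G)
=H^2(G,\CC^\times)\rtimes\operatorname{Out}(G).$$
The description of this group for simple $G$ is in \cite[Sect.\ 7]{NR}.

Let $\alpha$ be the image of $\varphi(i)$ in $\operatorname{Out}(G)$, where
$i\ne0$. Then $V\otimes M\cong M\otimes\alpha(V)$ for $V\in\cC_0$ and
$M\in\cC_i$. Since $R(\tilde G)$ is commutative, $V-\alpha(V)$ is annihilated by
every character with central character $i$. These characters vanish
simultaneously only at elements that are conjugate to all their multiples by $Z$.
Such elements have characteristic polynomial $x^m+(-1)^m$ and form a single
class. So the permutation of the classes of $G$ induced by $\alpha$ fixes all
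classes but at most one, and hence all of them. By \cite[Theorem C]{FS}, a
class-preserving automorphism of a finite simple group is inner. Thus $\varphi$
has values in $H^2(G,\CC^\times)$.

The map $\varphi$ is injective, because $\cC_i$ has no invertible object for
$i\ne0$. The Schur multiplier of $G$ has exactly one subgroup of order $m$; this
includes the exceptional multipliers of $PSL_2(9)$ and $PSL_3(4)$. So $\varphi$
is unique up t an automorphism of $\hat Z$. Since the same argument applies to
$\Rep\tilde G$, the theorem follows.
\end{proof}

\noindent
{\em Remarks.}
(1). Twists of $\CC G$ correspond to subgroups of $G$ with a non-degenerate
$2$-cocycle \cite{Mov}. So Theorem \ref{main} reduces the classification of
finite quantum groups with these fusion rules to group theory. For $PSL_2(q)$,
such a subgroup has no non-trivial cyclic Sylow subgroup and is not dihedral of
order greater than $4$. By Dickson's list it is abelian. Thus every deformation
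of $PSL_2(q)$ comes from an abelian subgroup, as those of \cite{Wang} do.

(2). Finite quantum groups obtained from special linear groups over finite fields
by graded twisting, the construction that realizes cocycles as in
Theorem \ref{covers}, are studied in \cite{BP}.

(3). The assumption $|N_G(P):T|=2$ is what limits \eqref{final} to two unknown
dimensions. In higher rank, the corresponding relation among character degrees
has more terms, and it does not by itself force two of them to be coprime. The
results of Sects.\ 2 and 3 remain available for the following problem.

\begin{PROB}
Is every fusion category with the fusion rules of a non-abelian finite simple
group $G$ equivalent to $\Rep G$?
\end{PROB}

\begin{thebibliography}{99}

\bibitem{Ban} Banica, T.: Fusion rules for representations of compact quantum
groups, {\em Exposition. Math.} {\bf 17} (1999), 313--337.

\bibitem{BP} Bichon, J. and Paradis, M.: Some isomorphism results for graded
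twistings of function algebras on finite groups, arXiv:2003.05172.

\bibitem{DLN} Dong, C., Lin, X. and Ng, S.-H.: Congruence property in conformal
field theory, {\em Algebra Number Theory} {\bf 9} (2015), 2121--2166.

\bibitem{EGNO} Etingof, P., Gelaki, S., Nikshych, D. and Ostrik, V.:
{\em Tensor Categories}, Amer. Math. Soc., 2015.

\bibitem{ENO1} Etingof, P., Nikshych, D. and Ostrik, V.: On fusion categories,
{\em Ann. of Math.} {\bf 162} (2005), 581--642.

\bibitem{ENO2} Etingof, P., Nikshych, D. and Ostrik, V.: Fusion categories and
homotopy theory, {\em Quantum Topol.} {\bf 1} (2010), 209--273.

\bibitem{ENO3} Etingof, P., Nikshych, D. and Ostrik, V.: Weakly group-theoretical
and solvable fusion categories, {\em Adv. Math.} {\bf 226} (2011), 176--205.

\bibitem{FS} Feit, W. and Seitz, G. M.: On finite rational groups and related
topics, {\em Illinois J. Math.} {\bf 33} (1989), 103--131.

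\bibitem{KW} Kazhdan, D. and Wenzl, H.: Reconstructing monoidal categories,
{\em Adv. Soviet Math.} {\bf 16}:2 (1993), 111--136.

\bibitem{KLST} Kimmerle, W., Lyons, R., Sandling, R. and Teague, D. N.:
Composition factors from the group ring and Artin's theorem on orders of simple
groups, {\em Proc. London Math. Soc.} {\bf 60} (1990), 89--122.

\bibitem{LPR} Liu, Z., Palcoux, S. and Ren, Y.: Interpolated family of non
group-like simple integral fusion rings of Lie type, arXiv:2102.01663.

\bibitem{Mos} Moser, L.: Elementary surgery along a torus knot,
{\em Pacific J. Math.} {\bf 38} (1971), 737--745.

\bibitem{Mov} Movshev, M.: Twisting in group algebras of finite groups,
{\em Funct. Anal. Appl.} {\bf 27} (1993), 240--244.

\bibitem{NS} Ng, S.-H. and Schauenburg, P.: Congruence subgroups and generalized
Frobenius--Schur indicators, {\em Commun. Math. Phys.} {\bf 300} (2010), 1--46.

\bibitem{NR} Nikshych, D. and Riepel, B.: Categorical Lagrangian Grassmannians
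and Brauer--Picard groups of pointed fusion categories, {\em J. Algebra}
{\bf 411} (2014), 191--214.

\bibitem{Os} Ostrik, V.: Pivotal fusion categories of rank 3,
{\em Mosc. Math. J.} {\bf 15} (2015), 373--396.

\bibitem{Se} Serre, J.-P.: {\em Linear Representations of Finite Groups},
Springer-Verlag, 1977.

\bibitem{SF} Simpson, W. A. and Frame, J. S.: The character tables for
$SL(3,q)$, $SU(3,q^2)$, $PSL(3,q)$, $PSU(3,q^2)$, {\em Canad. J. Math.} {\bf 25}
(1973), 486--494.

\bibitem{Su} Suzuki, M.: On a class of doubly transitive groups,
{\em Ann. of Math.} {\bf 75} (1962), 105--145.

\bibitem{Tu} Turaev, V. G.: {\em Quantum Invariants of Knots and 3-Manifolds},
de Gruyter, 1994.

\bibitem{Wang} Wang, S.: Rieffel type discrete deformation of finite quantum
groups, arXiv:math/9807092.

\bibitem{Ward} Ward, H. N.: On Ree's series of simple groups,
{\em Trans. Amer. Math. Soc.} {\bf 121} (1966), 62--89.

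\end{thebibliography}
\end{document}
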